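\documentclass[12pt]{amsart}
\usepackage{fullpage,amssymb,mathrsfs,enumerate}

\newcommand{\defi}[1]{\textsf{#1}}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\UU}{\mathbb U}
\newcommand{\VV}{\mathbb V}
\newcommand{\OO}{\mathscr O}
\newcommand{\EE}{\mathscr E}
\newcommand{\TT}{\mathscr T}
\newcommand{\calX}{\mathcal X}
\newcommand{\calS}{\mathcal S}
\newcommand{\Kbar}{{\overline K}}
\newcommand{\Qbar}{{\overline\Q}}
\newcommand{\St}{\widetilde S}
\newcommand{\HH}{\operatorname{H}}
\newcommand{\dR}{{\operatorname{dR}}}
\newcommand{\et}{{\textup{\'et}}}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Griff}{Griff}
\DeclareMathOperator{\AJ}{AJ}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}

\numberwithin{equation}{section}
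\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{proposition}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{setup}[equation]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\begin{document}

\title{Chow groups of Calabi--Yau threefolds modulo primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schoen, Rosenschon--Srinivas, and Totaro found abelian threefolds whose Chow group of $1$-cycles is infinite modulo a prime. We prove that this happens for every Calabi--Yau threefold over an algebraically closed field of characteristic~$0$, and for every prime $p$. In particular, it happens for every smooth quintic threefold over $\Qbar$. The cycles come from critical points of $p$-adic power series attached to nodal surfaces, and they are detected by the $p$-adic Abel--Jacobi map, with no hypothesis on the reduction at $p$. As an application, every complex Calabi--Yau threefold has infinite Witt group.
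\end{abstract}

\maketitle

\section{Introduction}

\subsection{Chow groups modulo a prime}

For a smooth projective variety $X$ over an algebraically closed field of characteristic~$0$, let $\CH^i(X)$ be the Chow group of codimension-$i$ cycles. Let $p$ be a prime. The quotient $\CH^i(X)/p$ is finite for divisors and for $0$-cycles, so the first place where it can be infinite is $\CH^2$ of a threefold.

C.~Schoen~\cite{Schoen} gave the first examples: $\CH^2(E^3_\Qbar)/p$ is infinite for the Fermat cubic $E$ and $p\equiv 1\pmod 3$. A.~Rosenschon and V.~Srinivas~\cite{RS} treated the very general principally polarized abelian threefold for large $p$, and B.~Totaro~\cite{Totaro} treated it for all $p$. Later H.~Diaz~\cite{Diaz} handled products of very general elliptic curves, and F.~Scavia~\cite{Scavia} extended Schoen's example to all $p>5$. All these proofs rely on explicit cycles on particular abelian varieties.

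By a \defi{Calabi--Yau threefold} we mean a smooth projective geometrically connected threefold with trivial canonical bundle and $\HH^1(X,\OO_X)=0$. We determine what happens for all of them.

\begin{theorem}\label{T:global}
Let $k$ be an algebraically closed field of characteristic~$0$. Let $X$ be a Calabi--Yau threefold over $k$. Then $\CH^2(X)/p$ is infinite for every prime $p$.
\end{theorem}

\begin{remark}
Let $\Griff^2(X)$ be the group of homologically trivial codimension-$2$ cycles modulo algebraic equivalence. Algebraically trivial classes form a divisible group, so Theorem~\ref{T:global} says that $\Griff^2(X)/p$ is infinite. The first nondivisible Griffiths groups were found by S.~Bloch and H.~Esnault~\cite{BE}.
\end{remark}

\begin{remark}
H.~Clemens~\cite{Clemens83} proved that $\Griff^2(X)$ has infinite rank for a very general quintic threefold, and C.~Voisin~\cite{Voisin} proved the same for a very general deformation of any nonrigid Calabi--Yau threefold. Infinite rank gives no information modulo $p$, since a group of infinite rank may be divisible. Also, Theorem~\ref{T:global} has no genericity hypothesis: $X$ may be rigid, or defined over a number field.
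\end{remark}

\subsection{The $p$-adic Abel--Jacobi map}

We deduce Theorem~\ref{T:global} from a statement over a $p$-adic field, for the same prime $p$.

\begin{setup}\label{S:local}
Let $K$ be a finite extension of $\Q_p$. Let $X$ be a Calabi--Yau threefold over $K$, with arbitrary reduction. Let $V:=\HH^3_\et(X_\Kbar,\Q_p(2))$. The Abel--Jacobi map and the Bloch--Kato exponential are homomorphisms
\[
 \CH^2(X_\Kbar)_{\hom}\otimes\Q\ \xrightarrow{\ \AJ\ }\ \varinjlim_L \HH^1(L,V)\ \xleftarrow{\ \exp\ }\ \HH^3_\dR(X_\Kbar)/\Fil^2,
\]
where $L$ ranges over the finite extensions of $K$. Let $J$ be the $\Q$-vector space $\exp^{-1}(\operatorname{im}\AJ)$. Cup product pairs $J$ with $\Fil^2\HH^3_\dR(X)$, with values in $\Kbar$.
\end{setup}

\begin{theorem}\label{T:local}
In Setup~\ref{S:local}, let $\alpha\in\Fil^2\HH^3_\dR(X)$ be nonzero. Then the $\Q_p$-span of $\langle J,\alpha\rangle$ in $\Kbar$ is infinite-dimensional.
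\end{theorem}

As in~\cite{Voisin}, our cycles are divisors on surfaces $S\subset X$ of large degree $d$. Because $K_X$ is trivial, the Noether--Lefschetz locus of a class $\partial\Gamma\in\HH_2(S)$ is the critical locus of the function $\int_\Gamma\Omega$, where $\Omega$ is a holomorphic $3$-form (cf.~\cite{Clemens05}). Near a nodal surface, the vanishing thimbles give a lattice of such functions, and they converge $p$-adically. D.~Maulik and B.~Poonen~\cite[\S4]{MP} described Noether--Lefschetz loci by a lattice of $p$-adic power series in the case of good reduction, using~\cite[Theorem~3.8]{BerthelotOgus}. We prove the form of this description that we need in arbitrary reduction.

Making a point over a finite extension $K'$ critical imposes $[K':\Q_p]$ linear conditions over $\Q_p$ for each parameter of $S$. There are too many parameters for this to be possible. So we first work in the subfamily of surfaces $f_1\cdots f_d=g^d$, which has $O(d)$ parameters and has a member with on the order of $d^3$ nodes. There we can prescribe both a critical point and an arbitrary value in $K'$. We then use the vanishing cycles of the $A_{d-1}$ singularities of these surfaces as Lagrange multipliers, to pass to critical points in the full linear system.

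\begin{remark}
It would not suffice to prove Theorem~\ref{T:local} for $\alpha=\Omega$. The class $\alpha$ needed for Theorem~\ref{T:global} is supplied by Lemma~\ref{L:place}, and we have no control over it.
\end{remark}

\subsection{Applications}

\begin{corollary}
Let $X$ be a complex Calabi--Yau threefold. Then the unramified cohomology group $\HH^3_{\mathrm{nr}}(X,\Z/p)$ is infinite for every prime $p$, and the Witt group of $X$ is infinite.
\end{corollary}

\begin{proof}
The sequence $\HH^3_{\mathrm{nr}}(X,\Z/p)\to\CH^2(X)/p\to\HH^4(X,\Z/p)$ is exact~\cite{BlochOgus}. A smooth complex threefold with infinite $\CH^2/2$ has infinite Witt group \cite{Parimala}, \cite[Theorem~1.4]{TotaroWitt}.
\end{proof}

The proof of Theorem~\ref{T:global} also gives the following.

\begin{corollary}\label{C:cover}
Let $X'$ be a smooth projective complex variety with a surjective morphism to a Calabi--Yau threefold. Then $\CH^2(X')/p$ is infinite for every prime $p$.
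\end{corollary}

\subsection{Outline of the article}

Section~\ref{S:notation} fixes notation. Section~\ref{S:coniveau} relates divisibility of cycles to the Abel--Jacobi map. Section~\ref{S:family} studies the surfaces $f_1\cdots f_d=g^d$ over $\C$. Section~\ref{S:cycles} turns $p$-adic critical points into cycles, and Section~\ref{S:multipliers} carries out the Lagrange multiplier argument. The two theorems are proved in Section~\ref{S:proofs}.

\section{Notation}\label{S:notation}

For a $p$-adic representation $E$ of the Galois group of a finite extension of $\Q_p$, we use Fontaine's modules $D_\dR(E)$ and $D_{\mathrm{pst}}(E)$, and we put
\[
 D_e(E):=D_{\mathrm{pst}}(E)^{\varphi=1,\,N=0}\subseteq D_\dR(E)\otimes\Qbar_p.
\]
This is a finite-dimensional $\Q_p$-vector space. If $E$ is de Rham, the kernel of
\[
\exp\colon (D_\dR(E)/\Fil^0)\otimes\Qbar_p\to\varinjlim_L\HH^1(L,E)
\]
is the image of $D_e(E)$ \cite[\S3]{BK}.

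For a morphism $S\to X$, the groups $\HH_i(X,S)$ and $\HH^i(X,S)$ are those of the mapping cone. Betti (co)homology has coefficients in $\Q$ unless specified. We identify $\HH_2$ and $\HH^2$ of a smooth projective surface. To use complex analysis on varieties over $\Qbar_p$, we fix an isomorphism of fields $\Qbar_p\simeq\C$.

\section{Basic facts on coniveau}\label{S:coniveau}

Let $X$ be as in Setup~\ref{S:local}. Let $N_n\subseteq\HH^3_\et(X_\Kbar,\Z/p^n(2))$ be the group of classes that vanish on some dense Zariski open subset. Define
\[
 V':=(\varprojlim N_n)\otimes\Q\subseteq V.
\]
The first lemma is a version of the argument of \cite{BE} and~\cite{Totaro}.

\begin{lemma}\label{L:finite}
Let $A\subseteq\CH^2(X_\Kbar)_{\hom}$ be a subgroup such that $A/p$ is finite. Then the image of $\AJ(A)$ in $\varinjlim_L\HH^1(L,V/V')$ has finite-dimensional $\Q_p$-span.
\end{lemma}

\begin{proof}
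Let $Q_n:=\HH^3_\et(X_\Kbar,\Z/p^n(2))/N_n$. Let $Z$ be a homologically trivial cycle defined over $L$. Its Abel--Jacobi class is represented by $\sigma\mapsto\sigma\gamma-\gamma$, where $\gamma\in\HH^3_\et(X_\Kbar-|Z|,\Z_p(2))$ has boundary $[Z]$.

Suppose that $Z\in p^n\CH^2(X_\Kbar)$. Then $Z$ is divisible by $p^n$ in $\CH_1(D)$ for some divisor $D\supseteq|Z|$, so its class in $\HH^4_D(X_\Kbar,\Z/p^n(2))$ is zero. Hence $\gamma\bmod p^n$ agrees outside $D$ with a class $\beta$ on $X_\Kbar$, and $\sigma\gamma-\gamma=\sigma\beta-\beta$ in $Q_n$. Thus $\AJ(Z)$ vanishes in $\HH^1(L,Q_n)$.

Let $Z_1,\dots,Z_s\in A$ generate $A/p$; they generate $A/p^n$ for all $n$. Given $Z\in A$, choose $L$ over which $Z$ and the $Z_i$ are defined. For every $n$, the class $\AJ(Z)$ is a combination of the $\AJ(Z_i)$ in $\HH^1(L,Q_n)$. By compactness of $\Z_p^s$, it is a $\Z_p$-combination of them in $\varprojlim\HH^1(L,Q_n)=\HH^1(L,\varprojlim Q_n)$. Finally, $(\varprojlim Q_n)\otimes\Q=V/V'$.
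\end{proof}

\begin{lemma}\label{L:proper}
We have $V'\ne V$.
\end{lemma}

\begin{proof}
We omit Tate twists. The Hodge--Tate spectral sequence degenerates, so the image of its edge map $\operatorname{HT}\colon V\to\HH^0(X_{\C_p},\Omega^3)$ spans the target \cite[\S3]{ScholzeSurvey}. The target is nonzero, so it suffices to show that $\operatorname{HT}(x)=0$ for $x\in\varprojlim N_n$.

Inside a small polydisk in $X_{\C_p}$, choose an affinoid open $U$ with ring of integers $A:=\mathcal O_{\C_p}\langle T_1^{\pm1},T_2^{\pm1},T_3^{\pm1}\rangle$. For $h\in A$ of Gauss norm $1$, let $U_h:=\{|h|=1\}$. The pro-\'etale cohomology of $\widehat\OO^+/p^n$ on $U_h$ is almost isomorphic to the group cohomology for the $\Z_p^3$-cover that extracts all $p$-power roots of the $T_i$ \cite[\S\S4--5]{Scholze}. Projecting onto the monomials with integral exponents and multiplying by $p$ gives maps
\[
 \HH^3_\et(U_h,\Z/p^n)\longrightarrow \HH^3(\Z_p^3,A[1/h]/p^n)=A[1/h]/p^n,
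\]
compatible with changing $h$ and $n$. Taking $h=1$ and $n\to\infty$, we obtain from $x$ an element $a\in A$. Up to a nonzero constant, it is the coefficient of $\bigwedge_i dT_i/T_i$ in $\operatorname{HT}(x)|_U$ \cite[\S3]{ScholzeSurvey}.

For each $n$, the class $x\bmod p^n$ vanishes on a dense Zariski open subset, and hence on some $U_h$. The map $A/p^n\to A[1/h]/p^n$ is injective because the Gauss norm is multiplicative. So $a\in p^nA$ for all $n$, and $\operatorname{HT}(x)=0$.
\end{proof}

\begin{lemma}\label{L:place}
Let $X_\C$ be a complex Calabi--Yau threefold. For a suitable isomorphism $\C\simeq\Qbar_p$, it has a model $X$ as in Setup~\ref{S:local} for which some nonzero $\alpha\in\Fil^2\HH^3_\dR(X)$ is orthogonal to $D_\dR(V')$.
\end{lemma}

\begin{proof}
The definition of $V'\subseteq V$ depends only on the scheme $X_\C$. Spread $X_\C$ out to a smooth projective family over a smooth connected $\Q$-variety $\mathcal B$ with function field $k_0\subset\C$. Then $V'$ is stable under $\operatorname{Aut}(\C/k_0)$, so $E:=V/V'$ defines a local system on $\mathcal B$. It is nonzero by Lemma~\ref{L:proper}.

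Let $s\in\mathcal B$ be a closed point, with residue field $F$. Then $E_s$ is de Rham above $p$ and pure of weight $-1$. So $\det\operatorname{Ind}_F^\Q E_s$ is a positive power of the cyclotomic character times a character of finite order. Hence, for some place $v$ of $F$ above $p$, the Hodge--Tate decomposition of $E_s$ at $v$ contains $\C_p(i)$ with $i>0$.

Let $K:=F_v$. Since $K$ has infinite transcendence degree, there is a $K$-point of $\mathcal B$ near $s$ that lies over the generic point. It gives an embedding $k_0\to K$, which we extend to an isomorphism $\C\simeq\Qbar_p$. The Hodge--Tate weights of a de Rham local system on a connected variety are constant \cite[Theorem~1.1]{LZ}. So $D_\dR(E)\ne\Fil^0D_\dR(E)$ at this point; that is, $D_\dR(V')+\Fil^2\ne\HH^3_\dR(X)$. Since $\Fil^2$ is its own orthogonal complement, the lemma follows.
\end{proof}

\section{A family of surfaces and its monodromy}\label{S:family}

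\subsection{Goal of this section}

\begin{setup}\label{S:deform}
Let $X$ be a Calabi--Yau threefold over a field of characteristic~$0$. Let $\alpha\in\Fil^2\HH^3_\dR(X)$ be nonzero. Let $H$ be four times a very ample divisor. Choose a smooth curve $T$ with a rational point $0$ and a local parameter $\tau$ there, a smooth projective deformation $\calX\to T$ of $(X,H)$, and a nowhere vanishing relative $3$-form $\Omega$ such that $\nabla_{\partial_\tau}\Omega=\alpha$ at $0$.
\end{setup}

These choices are possible after a finite extension of the ground field. Indeed, $(X,H)$ is unobstructed by the Bogomolov--Tian--Todorov theorem and the vanishing of $\HH^2(X,\OO_X)$. Since $\HH^1(X,T_X)\simeq\Fil^2/\Fil^3$, we can achieve the equality modulo $\Fil^3$. Then multiply $\Omega$ by a function $1+c\tau$.

Let $R:=\bigoplus_n\HH^0(X,nH)$, and let $d\ge4$. Let $Y$ be the variety of tuples $(f_1,\dots,f_d,g)\in R_1^{d+1}$ whose divisors are smooth and form a simple normal crossing divisor, modulo the rescalings that preserve the rational function
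\[
 \phi:=f_1\cdots f_d/g^d.
\]
Thus $Y$ is a $\mathbb G_m$-bundle over an open subset of $|H|^{d+1}$, of dimension
\[
 m:=(d+1)\dim|H|+1.
\]
We call the fibers of this bundle \defi{pencils}. For $y\in Y$, let $S_y$ be the surface $f_1\cdots f_d=g^d$. It has $A_{d-1}$ singularities along the finite set
\[
 \Sigma:=\bigcup_{i<j}\{f_i=f_j=g=0\}.
\]
Its other singular points are the critical points of $\phi$ with value $1$. Let $Y^\circ\subseteq Y$ be the open set where there are none of these. Over $Y^\circ$, the minimal resolutions $\St_y$ form a smooth projective family, and $\HH^1(\St_y)=\HH^3(\St_y)=0$. All of this extends over a neighborhood of $0$ in $T$; we write $(y,\tau)$ for local coordinates on the resulting deformation of $Y$.

Suppose that the ground field is $\C$. A \defi{thimble} is a class in $\HH_3(X,\St_y)$ obtained by parallel transport from the Lefschetz thimble of a critical point of $\phi$ in a general pencil. For a flat family $\Gamma$ of classes in $\HH_3(X,\St_y;\C)$, define the holomorphic function
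\[
 W_\Gamma(y,\tau):=\frac1{2\pi i}\int_\Gamma\Omega.
\]
Its derivatives will be evaluated at $\tau=0$.

\begin{proposition}\label{P:independent}
For $\sigma=1,\dots,n$, suppose given an instance of Setup~\ref{S:deform} over $\C$, all with the same $m$. Suppose given a small ball in each $Y_\sigma^\circ$, and $r$ thimbles $\Gamma_{\sigma,1},\dots,\Gamma_{\sigma,r}$ over it with pairwise orthogonal boundaries. For $\mu\in\C^r$, let $W_{\sigma,\mu}:=\sum_j\mu_jW_{\Gamma_{\sigma,j}}$. Assume that $r>2nm$. Then the following hold for all $(y_\sigma)$ in the product of the balls, outside a proper analytic subset.
\begin{enumerate}[\upshape (a)]
\item The linear map $\C^r\to(\C^{m+1})^n$ sending $\mu$ to $\bigl(\partial_yW_{\sigma,\mu}(y_\sigma),\partial_\tau W_{\sigma,\mu}(y_\sigma)\bigr)_\sigma$ is surjective.
\item There is $\mu$ such that $\partial_yW_{\sigma,\mu}(y_\sigma)=0$ for all $\sigma$ and the Hessian $\partial_y^2W_{1,\mu}(y_1)$ is nondegenerate.
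\end{enumerate}
\end{proposition}

We prove this in Section~\ref{S:proof independent}.

\subsection{Tangent and normal spaces}

\begin{lemma}\label{L:normal}
The map $Y\to|dH|$ is an immersion. At each point, its normal space can be written as $\bigoplus_{k=0}^{d-2}g^kR'_k$, where $R'_k\subseteq R_{d-k}$ is a subspace on which restriction to $\Sigma$ is injective.
\end{lemma}

\begin{proof}
The ring $R$ is Cohen--Macaulay of dimension $4$, by Kodaira vanishing and $\HH^1(\OO_X)=\HH^2(\OO_X)=0$. Let $I$ be the ideal generated by the products $\prod_{j\ne i}f_j$. These are the maximal minors of a $d\times(d-1)$ matrix, and $I$ has height~$2$. So $R/I$ is Cohen--Macaulay of dimension~$2$. Therefore $g$ is a nonzerodivisor on $R/I$, and $R/(I,g)$ has positive depth. Its $\operatorname{Proj}$ is the reduced scheme $\Sigma$, so its graded pieces inject into the spaces of sections on $\Sigma$.

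The derivative of the equation of $S_y$ in the direction $(a_1,\dots,a_d,a)$ is
\[
 \sum_i a_i\prod_{j\ne i}f_j-d\,a\,g^{d-1}.
\]
Suppose that this is a constant multiple of the equation. Reducing modulo $I$ shows that $a$ is proportional to $g$, and then reducing modulo $f_i$ shows that $a_i$ is proportional to $f_i$. So the direction is a rescaling that preserves $\phi$. This proves the first claim. The derivatives span $I_d+g^{d-1}R_1$, so we may take $R'_k$ to be any complement of $(I,g)_{d-k}$ in $R_{d-k}$.
\end{proof}

Let $F$ be the equation of a surface $S\in|dH|$ with only rational double points, and let $\St$ be its minimal resolution. The map $v\mapsto\Res(v\Omega/F)$ is an isomorphism from the tangent space $R_d/\langle F\rangle$ to $\Fil^2\HH^2(\St)$. Over $\C$, differentiating under the integral sign gives
\begin{equation}\label{E:derivative}
 \partial_v\int_\Gamma\Omega=\pm\int_{\partial\Gamma}\Res(v\Omega/F).
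\end{equation}
For $y\in Y^\circ$, let $\TT_y\subseteq\Fil^2\HH^2(\St_y)$ be the image of $T_yY$. It is totally isotropic, and it has dimension $m$ by Lemma~\ref{L:normal}.

\subsection{Monodromy}

For the rest of Section~\ref{S:family} we work over $\C$. Let $\UU\subseteq\HH_3(X,\St_y)$ be the local system on $Y^\circ$ spanned by the thimbles. Let $\VV:=\partial\UU\subseteq\HH^2(\St_y)$.

\begin{lemma}\label{L:monodromy}\hfill
\begin{enumerate}[\upshape (a)]
\item We have $\HH^2(\St_y)=\VV\oplus\VV^\perp$, and $\VV^\perp$ is of type $(1,1)$.
\item The sequence $0\to\HH_3(X)\to\UU\to\VV\to0$ is exact.
\item The monodromy on $\UU$ is Zariski dense in the group $\Or(\VV)\ltimes\Hom(\VV,\HH_3(X))$ of automorphisms that fix $\HH_3(X)$ pointwise and induce an isometry of $\VV$.
\end{enumerate}
\end{lemma}

Part~(b) is an analogue of a theorem of C.~Schnell~\cite{Schnell} for complete linear systems.

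\begin{proof}
\emph{Step 1: the thimbles of a general pencil form one orbit up to sign.}
For fixed $f_1,\dots,f_d$ and a point $x$ where they do not vanish, criticality of $\phi$ at $x$ is a linear condition on the $1$-jet of $g$. Since $H$ is $4$-jet ample, the variety of tuples $(f_i,g)$ with a marked critical point is irreducible, and so is the variety of tuples with two distinct ordered critical points. Prescribing jets of $g$ shows that, in a general pencil, the critical points are nondegenerate and have distinct values. It also shows that some pencil has a critical point of type $A_2$.

Hence, as the pencil varies, its set of thimbles is preserved and its critical points are permuted doubly transitively. Near the $A_2$ point, two critical points have vanishing cycles with intersection number $\pm1$, so this is true of any two critical points. The local monodromy attached to a thimble $\Gamma$ is the reflection $x\mapsto x+(\partial x\cdot\partial\Gamma)\Gamma$. Two thimbles whose boundaries meet once are conjugate up to sign under their reflections. This proves the claim.

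\smallskip
\emph{Step 2: the reflections generate.}
Fix a general pencil $f_1\cdots f_d=cg^d$. Let $P\subset\C^\times$ be the set of noncritical values $c$, and let $\calS\to P$ be the resolved family. Let $G$ be the Zariski closure of its monodromy on $\HH_3(X,\St)\oplus\HH_2(\St)$. Let $G_0$ be the normal algebraic subgroup generated by the reflections.

The monodromy at $c=0$ is unipotent. Indeed, away from $\Sigma$ the family is semistable. At a point of $\Sigma$ it is $ab=cz^d$, and $d$ successive blow-ups, starting with the ideal $(a,z)$, give charts that are smooth over the $c$-line or of the form $a'b=c$.

The monodromy at $c=\infty$ has finite order. Indeed, for $c=w^{-d}$ the surface is $\{z^d=f_1\cdots f_d,\ g=wz\}$ in the total space of $\OO_X(H)$. This family extends across $w=0$, locally trivially near its singular points, and it maps to $X$.

In $G/G_0$ these two monodromies are inverse to each other, so they are trivial. Thus $G=G_0$.

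\smallskip
\emph{Step 3: proof of \textup{(a)} and \textup{(b)}.}
By Step~2, $\VV^\perp=\HH^2(\St)^G$. Semisimplicity of the monodromy gives the direct sum. By the global invariant cycle theorem~\cite{HodgeII}, the invariants come from a smooth compactification of $\calS$. This is birational to $X$, so it has $h^{2,0}=0$. This proves~(a).

The map $\HH^3(X)\to\HH^3(\calS)$ is injective. Indeed, $\calS$ contains the complement in $X$ of finitely many ample surfaces with only rational singularities. Their resolutions have $\HH^1=0$, so \cite[8.2.8]{HodgeIII} applies. Consequently the kernel of
\[
 \HH^3(X\times P)=\HH^3(X)\oplus\bigl(\HH^2(X)\otimes\HH^1(P)\bigr)\longrightarrow\HH^3(\calS)
\]
is pure of weight $4$, and it projects to zero in $\HH^3(X)$.

Now a class in $\HH^3(X,\St)$ that annihilates $\UU$ is $G$-invariant by Step~2. It therefore extends to $\HH^3(X\times P,\calS)$, so its image in $\HH^3(X)$ is zero. Dually, $\HH_3(X)\subseteq\UU$. This proves~(b).

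\smallskip
\emph{Step 4: proof of \textup{(c)}.}
An algebraic subgroup of an orthogonal group that is generated by the reflections in one spanning orbit is finite or is the whole group \cite[Lemme~4.4.2]{WeilII}. The action of $G$ on $\VV$ is absolutely irreducible by Step~1 and~(a). If its image were finite, the intersection form on $\VV$ would be definite. But $\VV$ contains classes of square $-2$, and $\VV_\C$ contains $\HH^{2,0}(\St)\ne0$. So $G$ surjects onto $\Or(\VV)$.

The image of $G$ in $\operatorname{GL}(\UU)$ meets $\Hom(\VV,\HH_3(X))$ in $\Hom(\VV,A)$ for some subspace $A$. Then $G$ acts on $\UU/A$ through $\Or(\VV)$, so $\UU/A\simeq\VV\oplus\HH_3(X)/A$ equivariantly. A thimble is negated by its reflection, so its second component is zero. Since the thimbles span, $A=\HH_3(X)$.
\end{proof}

\subsection{A nondegenerate Hessian}

We use the following Ax--Schanuel theorem. Its use to prove transversality statements in Hodge theory follows~\cite{BKU}.

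\begin{theorem}[{\cite[Theorem~A]{BCFN}}]\label{T:AS}
Let $G$ be a connected semisimple group. Let $\mathcal P\to Z$ be a principal $G$-bundle over a smooth irreducible complex variety, with a flat algebraic connection whose leaves are Zariski dense. If an analytic arc in a leaf lies in an algebraic subvariety of $\mathcal P$ of dimension at most $\dim G$, then its projection is not Zariski dense in $Z$.
\end{theorem}

\begin{lemma}\label{L:Hessian}
There exist $y\in Y^\circ$ and $\Gamma\in\UU_{y,\C}$ with $(\partial\Gamma)^2=1$ such that $y$ is a nondegenerate critical point of $W_\Gamma|_Y$.
\end{lemma}

\begin{proof}
Trivialize $\VV$ over a ball in $Y^\circ$. Consider the manifold
\[
 \mathcal I:=\{(y,\delta):\delta\in\VV_\C,\ \delta\perp\TT_y\}.
\]
By~\eqref{E:derivative}, its points are the pairs $(y,\partial\Gamma)$ with $y$ critical for $W_\Gamma|_Y$. The kernel of the differential of $\mathcal I\to\VV_\C$ is the kernel of the Hessian.

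Suppose that the lemma is false. Then the general fiber of $\mathcal I\to\VV_\C$ has positive dimension. So there is a point $y$ that is Hodge generic for $\HH^3(X)\oplus\VV$, an arc through $y$, and a flat class $\delta$ with $\delta^2=1$ that is orthogonal to $\TT$ along the arc. Let $Z$ be a resolution of the Zariski closure of the arc in $Y^\circ$.

By Lemma~\ref{L:monodromy}, the Mumford--Tate group of $\HH^3(X)\oplus\VV_y$ contains $1\times\SO(\VV_y)$. The connected algebraic monodromy group of $\VV|_Z$ is normalized by the generic Mumford--Tate group \cite[Theorem~1]{Andre}. So it is $\SO(\VV_y)$ or trivial.

Suppose that it is $\SO(\VV_y)$. Let $\mathcal P$ be the bundle of isometries from $\VV_{y,\C}$ to the fibers of the algebraic vector bundle of $\VV|_Z$. After passing to a cover of degree at most $2$, we may replace $\mathcal P$ by a principal $\SO(\VV_y)$-subbundle with dense leaves. The condition that the image of $\delta$ be orthogonal to $\TT$ defines a subvariety of codimension $m\ge\dim Z$. This subvariety contains the horizontal lift of the arc, contradicting Theorem~\ref{T:AS}.

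Suppose that it is trivial. The monodromy of $\VV^\perp$ is finite, since $\VV^\perp$ has type $(1,1)$. So there is a nonconstant map $C\to Y^\circ$ from a smooth curve, passing through $y$, on which $\HH^2(\St)$ is constant. Let $\calS_C$ be the total space. The global invariant cycle theorem and Leray--Hirsch give an isomorphism of mixed Hodge structures $\HH^3(\calS_C)\simeq\HH^1(C)\otimes\HH^2(\St_y)$. The map $\calS_C\to X$ is dominant, so the pullback of $\Omega$ is a nonzero element of $\HH^1(\overline C)\otimes\VV_{y,\C}$. We obtain a nonzero morphism of Hodge structures
\[
 \HH^3(X)\otimes\VV_y\longrightarrow\HH^1(\overline C)(-2).
\]
Its kernel is stable under $1\times\SO(\VV_y)$. So its image is $A\otimes\VV_y$ for a nonzero quotient $A$ of $\HH^3(X)$. This has Hodge level at least $1+2$, whereas the target has level~$1$.
\end{proof}

\subsection{Proof of Proposition~\ref{P:independent}}\label{S:proof independent}

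Together, (a) and (b) form a Zariski open condition on the $2$-jets of the functions $W_{\Gamma_{\sigma,j}}$. It is independent of coordinates. By analytic continuation, it suffices to verify it at one point of the product of the universal covers of the $Y_\sigma^\circ$.

Give $\C^r$ the quadratic form $-2\sum\mu_j^2$. For each $\sigma$, the thimbles define a linear map $\iota_\sigma\colon\C^r\to\UU_{\sigma,\C}$ such that $\partial\iota_\sigma$ is isometric. By Witt's theorem, the group in Lemma~\ref{L:monodromy}(c) acts transitively on such maps. Since the monodromy is Zariski dense, it suffices to verify the condition for some points $y_\sigma$ and for \emph{some} such maps $\iota_\sigma$.

Take $y_\sigma$ and $\Gamma_\sigma$ as in Lemma~\ref{L:Hessian}. Since $r>2nm$, there is a totally isotropic subspace $\bigoplus_\sigma\TT'_\sigma\subset\C^r$ with $\dim\TT'_\sigma=m$, and a vector $\mu$ of square $1$ orthogonal to it. By Witt's theorem, we can choose $\partial\iota_\sigma$ to send $\TT'_\sigma$ onto $\TT_{y_\sigma}$ and $\mu$ to $\partial\Gamma_\sigma$. Then (b) holds.

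By~\eqref{E:derivative}, the $nm$ linear forms $\partial_yW_{\sigma,\bullet}(y_\sigma)$ are given by pairing with bases of the $\TT'_\sigma$, so they are independent. We may still add to $\iota_\sigma$ any linear map $\C^r\to\HH_3(X_\sigma,\C)$. This does not change the $y$-derivatives. On $\HH_3(X_\sigma,\C)$, the form $\Gamma\mapsto\partial_\tau W_\Gamma$ is $\frac1{2\pi i}\int_\Gamma\alpha_\sigma$, which is nonzero. So the $n$ forms $\partial_\tau W_{\sigma,\bullet}(y_\sigma)$ can be made arbitrary. Since $r\ge nm+n$, we obtain~(a). \qed

\section{From critical points to cycles}\label{S:cycles}

\subsection{Goal of this section}\label{S:series}

In this section and the next, $X$ is as in Setups \ref{S:local} and~\ref{S:deform}, and we replace $K$ by finite extensions as needed. Fix $y_0\in Y(K)$ such that the singular points of $S_{y_0}$ outside $\Sigma$ are nodes. Let $N:=\dim|dH|$. Let $M$ be a small \'etale neighborhood of $S_{y_0}$ in the relative linear system $|dH|$ over $T$, so $M$ is smooth of dimension $N+1$.

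Let $\nu$ be a singular point of $S_{y_0}$. The Morse lemma with parameters and Weierstrass preparation give \'etale coordinates $x_1,x_2,z$ on $\calX\times_TM$ over $M$, centered at $\nu$, in which the universal surface is
\[
 x_1x_2=h_\nu(z,t)\qquad(t\in M).
\]
Here $h_\nu$ is monic in $z$, of degree $n_\nu=d$ if $\nu\in\Sigma$ and $n_\nu=2$ otherwise. For $\nu\in\Sigma$, we take $z$ to be $g$ in a local trivialization of $H$; see Section~\ref{S:multipliers}.

Let $B\to M$ be the finite flat cover that orders the roots $s_{\nu,i}$ of all the $h_\nu$. It is generically \'etale, so $B$ is reduced of pure dimension $N+1$. Let $b_0\in B$ be the point above $y_0$. Over $B$ the surfaces $S_b$ have a simultaneous minimal resolution $\calS\to B$, with fibers $\St_b$ \cite{Artin}. It is a smooth proper algebraic space; for its analytification, see~\cite{CT}.

Let $\Lambda_\nu:=\{a\in\Z^{n_\nu}:\sum a_i=0\}$ and $\Lambda:=\bigoplus_\nu\Lambda_\nu$. Expand $\Omega$ at $\nu$ as $\sum\psi_{ij}(z,t)x_1^ix_2^j\,dx_1\,dx_2\,dz$, and put
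\[
 \Psi_\nu(z,t):=\sum_{j\ge0}\psi_{jj}(z,t)\frac{h_\nu(z,t)^{j+1}}{j+1}.
\]
For $\lambda=(a_{\nu,i})\in\Lambda$, define
\begin{equation}\label{E:W}
 W_\lambda:=\sum_{\nu,i}a_{\nu,i}\int_0^{s_{\nu,i}}\Psi_\nu\,dz,
 \qquad
 \theta_\lambda:=\sum_{\nu,i}a_{\nu,i}\int_0^{s_{\nu,i}}(d_t\Psi_\nu)\,dz.
\end{equation}
Thus $W_\lambda$ is a function on $B$, and $\theta_\lambda$ is a section of the pullback of $\Omega^1_M$ to $B$. Algebraic power series have positive radius of convergence, so these series converge near $b_0$, both $p$-adically and over $\C$. Since $\Psi_\nu$ vanishes at the roots $s_{\nu,i}$, we have $dW_\lambda=\theta_\lambda$ on $B$. We extend the notation linearly in $\lambda$. Call $b\in B$ \defi{$\lambda$-critical} if $\theta_\lambda(b)$ is a multiple of $d\tau$. This condition consists of $N$ equations.

In Definition~\ref{D:good} we will define a notion of \emph{good} point of $B(\Kbar)$. Good points lie in the fiber $\tau=0$, and they have the following properties.

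\begin{proposition}\label{P:cycles}\hfill
\begin{enumerate}[\upshape (a)]
\item The point $b_0$ is good.
\item Let $\gamma$ be an analytic map from a polydisk over a finite extension $L$ of $K$ to the fiber $\tau=0$ of $B$. If $\gamma(0)$ is good, then $\gamma(u)$ is good for all $L$-points $u$ near $0$.
\item Let $\lambda\in\Lambda_\Q$. Let $b$ be a good point that is isolated among the $\lambda$-critical points with $\tau=0$. Write $\theta_\lambda(b)=c\,d\tau$. Then $c\in\langle J,\alpha\rangle$.
\end{enumerate}
\end{proposition}

\subsection{Horizontal sections}

Let $\EE:=\HH^3_\dR(\calX_B,\calS/B)$. It is a filtered vector bundle with a Gauss--Manin connection, and there is a strict exact sequence
\[
 0\to\HH^2_\dR(\calS/B)/\HH^2_\dR(\calX_B/B)\to\EE\to\HH^3_\dR(\calX_B/B)\to0.
\]
Let $\widetilde\Omega\in\Fil^3\EE$ be the unique lift of $\Omega$.

\begin{lemma}\label{L:horizontal}
On a $p$-adic neighborhood of $b_0$ there are horizontal sections $\Gamma_\lambda$ of $\EE^\vee$, additive in $\lambda\in\Lambda$, such that:
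\begin{enumerate}[\upshape (a)]
\item $\langle\Gamma_\lambda,\widetilde\Omega\rangle=W_\lambda$;
\item $b$ is $\lambda$-critical if and only if $\Gamma_\lambda(b)$ annihilates $\Fil^2\HH^2_\dR(\St_b)$;
\item $\Gamma_\lambda(b_0)$ is an integral combination of the functionals
\[
\HH^3_\dR(X,\St_{b_0})\to\HH^3_\dR(\nu,C)=\HH^2_\dR(C)=K
\]
attached to the exceptional curves $C$ over the points $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
First work over $\C$. For $b$ near $b_0$, the part of $\St_b$ over a small ball around $\nu$ has second homology group $\Lambda_\nu$. Since the ball is contractible, each $\lambda$ defines a flat relative $3$-cycle. Let $\Gamma_\lambda$ be $(2\pi i)^{-1}$ times integration over it. Then (c) holds.

When $S_b$ is smooth, the root $e_i-e_j\in\Lambda_\nu$ is represented by the chain
\[
 x_1x_2=\rho\,h_\nu(z,t),\qquad 0\le\rho\le1,\qquad|x_1|=|x_2|,
\]
with $z$ on a path from $s_{\nu,j}$ to $s_{\nu,i}$. Integrating first over the argument of $x_1$ and then over $\rho$ gives~(a). By~\eqref{E:derivative}, we get $\langle\Gamma_\lambda,\Res(v\Omega/F)\rangle=\pm\theta_\lambda(v)$ for $v$ tangent to the linear system. Both identities extend to all of $B$ near $b_0$, since $B$ is reduced. This proves~(b).

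It remains to show that the Taylor expansion of $\Gamma_\lambda$ at $b_0$ converges $p$-adically. Let $e$ be an algebraic section of $\EE$. Over the generic points of $B$ the surface is smooth, so the restriction of $e$ to an affine \'etale chart at $\nu$ is represented by a $3$-form. Clearing denominators gives a nonzerodivisor $\Delta\in\OO_{B,b_0}$ such that $\Delta\langle\Gamma_\lambda,e\rangle$ is given by the first formula in~\eqref{E:W}, with regular $3$-forms on the charts in place of $\Omega$. So it converges. The completion of the ring of convergent germs is faithfully flat, so $\langle\Gamma_\lambda,e\rangle$ converges too.
\end{proof}

\subsection{A Lefschetz theorem in arbitrary reduction}

Let $Z$ be a smooth quasi-compact separated rigid space over $K$, viewed as an adic space. Let $\mathcal U\subset\OO_Z^\times$ be the sheaf of functions $f$ such that $f-1$ is locally topologically nilpotent. Following B.~Heuer~\cite{Heuer}, let $\overline\OO{}^\times:=\OO_Z^\times/\mathcal U$; we use the analytic topology. The morphism of complexes $(\log,d\log)\colon[\mathcal U\to\OO_Z^\times]\to\Omega_Z^\bullet$ defines
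\[
 \bar c_1\colon\HH^1(Z,\overline\OO{}^\times)_\Q\longrightarrow\HH^2_\dR(Z),
\]
compatibly with the first Chern class on $\operatorname{Pic}Z$.

\begin{lemma}\label{L:Lefschetz}\hfill
\begin{enumerate}[\upshape (a)]
\item If $Z$ is projective, then $\operatorname{im}(\bar c_1)\cap\Fil^1=c_1(\operatorname{Pic}Z)_\Q$.
\item Let $\mathcal Z$ be smooth and proper over a polydisk, and let $\delta$ be a horizontal section of its relative $\HH^2_\dR$. If $\delta(0)\in\operatorname{im}(\bar c_1)$, then $\delta(u)\in\operatorname{im}(\bar c_1)$ for $u$ near~$0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The logarithm is an isomorphism $\mathcal U\otimes\Q\to\OO_Z$. The image of $\bar c_1(x)$ in $\HH^2(Z,\OO_Z)$ is the logarithm of the boundary of $x$ in $\HH^2(Z,\mathcal U)_\Q$. If it vanishes, then $x$ lifts to $\HH^1(Z,\OO_Z^\times)_\Q$. Apply GAGA.

(b) The stalk of $\overline\OO{}^\times$ at a point depends only on the valued residue field. So this sheaf on $\mathcal Z$ restricts to the corresponding sheaf on $\mathcal Z_0$. The space $\mathcal Z_0$ is the intersection of the quasi-compact opens $\mathcal Z_D$ over smaller polydisks $D$. Therefore $\HH^1(\mathcal Z_0,\overline\OO{}^\times)=\varinjlim_D\HH^1(\mathcal Z_D,\overline\OO{}^\times)$. Extend a preimage of $\delta(0)$ to some $\mathcal Z_D$. Its class in the absolute cohomology $\HH^2_\dR(\mathcal Z_D)$ gives a horizontal section, which must be $\delta$.
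\end{proof}

\subsection{Comparison with \'etale cohomology}

For $b\in B(\Kbar)$ with $\tau(b)=0$, let $E_b$ be the dual of the geometric \'etale cohomology group $\HH^3_\et(X,\St_b;\Q_p(1))$. There is an exact sequence
\begin{equation}\label{E:extension}
 0\to V\to E_b\xrightarrow{\ \partial\ }\HH^2_\et(\St_b,\Q_p(1))\to\HH^4_\et(X_\Kbar,\Q_p(2)).
\end{equation}
Over a polydisk mapping to the fiber $\tau=0$ of $B$, the $E_b$ form a de Rham local system whose associated bundle with connection is the pullback of $\EE^\vee$. Here $\Fil^0$ is the annihilator of $\Fil^2\EE$. This is the relative comparison theorem \cite[Theorem~8.8]{Scholze} for $\calS$ and for $X$. Its comparison maps come from morphisms of complexes that are functorial in the family, so they pass to the cone and commute with restriction to a point. They respect Chern classes and Poincar\'e duality \cite[\S3]{BS}.

We also need K.~Shimizu's $p$-adic monodromy theorem, in the following form.

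\begin{theorem}[{\cite{Shimizu}; see \cite[\S3]{BS}}]\label{T:Shimizu}
Let $E$ be a de Rham local system on a closed polydisk over a finite extension $L$ of $\Q_p$. For all $L$-points $u$ near $0$, the parallel transport $D_\dR(E_0)\to D_\dR(E_u)$ is induced by an isomorphism $D_{\mathrm{pst}}(E_0)\to D_{\mathrm{pst}}(E_u)$ commuting with $\varphi$, $N$, and the Galois action.
\end{theorem}

\begin{definition}\label{D:good}
Let $b$ be a $\Kbar$-point of the neighborhood in Lemma~\ref{L:horizontal}, with $\tau(b)=0$. Call $b$ \defi{good} if for all $\lambda\in\Lambda$ we have $\Gamma_\lambda(b)\in D_e(E_b)$, and $\partial\Gamma_\lambda(b)\in\HH^2_\dR(\St_b)$ lies in $\operatorname{im}(\bar c_1)$ over some finite extension of $K$.
\end{definition}

\subsection{Proof of Proposition~\ref{P:cycles}}

The functionals in Lemma~\ref{L:horizontal}(c) come from Galois invariant elements of $E_{b_0}$, and their boundaries are divisor classes. This proves~(a). Part~(b) follows from Theorem~\ref{T:Shimizu} and Lemma~\ref{L:Lefschetz}(b).

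We prove~(c). Let $\Gamma:=\Gamma_\lambda(b)$. By Lemma~\ref{L:horizontal}(b), we have $\partial\Gamma\in\Fil^1$. So Lemma~\ref{L:Lefschetz}(a) gives a $\Q$-divisor $D$ on $\St_b$ with class $\partial\Gamma$. Its pushforward $Z$ to $X$ is homologically trivial by~\eqref{E:extension}. Up to sign, $\AJ(Z)$ is the class of the extension
\[
 0\to V\to E'\to\Q_p\to0
\]
obtained by pulling back \eqref{E:extension} along $c_1(D)$ (cf.~\cite[\S9]{Jannsen}). The element $\Gamma$ is a lift of $1$ to $D_e(E')$. Choose a lift $\Gamma'$ of $1$ to $\Fil^0D_\dR(E')$. By the definition of the exponential as a connecting map \cite[\S3]{BK}, the class of $E'$ is $\pm\exp(\Gamma-\Gamma')$. Thus $x:=\Gamma-\Gamma'$ lies in $J$.

Choose a section $\beta$ of $\Fil^2\EE$ near $b$ lifting $\nabla_{\partial_\tau}\Omega$. Since $\Gamma'$ annihilates $\Fil^2\EE$,
\[
 \langle x,\alpha\rangle=\langle\Gamma,\beta(b)\rangle.
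\]
The $\lambda$-critical locus is cut out by $N$ equations in a space of dimension $N+1$, and $b$ is isolated in its fiber $\tau=0$. So it contains an analytic arc through $b$, with parameter $u$, on which $\tau$ is nonconstant. Along this arc write $\theta_\lambda=c(u)\,d\tau$. By Griffiths transversality, $\nabla_{\partial_u}\widetilde\Omega-\tau'(u)\beta$ lies in $\Fil^2\HH^2_\dR(\St)$, which $\Gamma_\lambda$ annihilates along the arc. Hence
\[
 \tau'(u)\langle\Gamma_\lambda,\beta\rangle=\langle\Gamma_\lambda,\nabla_{\partial_u}\widetilde\Omega\rangle=\frac{dW_\lambda}{du}=\tau'(u)\,c(u).
\]
Cancel $\tau'(u)$ and set $u=0$ to get $\langle x,\alpha\rangle=c$. \qed

\section{Lagrange multipliers}\label{S:multipliers}

We keep the notation of Section~\ref{S:cycles}. Write $\Lambda=\Lambda_\Sigma\oplus\Lambda_{\mathrm{node}}$, according to the type of $\nu$. Near a point of $B$ at which the two roots of $h_\nu$ are distinct for every node $\nu$, the functions $W_\mu$ with $\mu\in\Lambda_{\mathrm{node}}$ descend to analytic functions on $M$.

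\begin{proposition}\label{P:multipliers}
Let $b_1$ be a good point lying over $y_1\in Y^\circ(\Kbar)$, close to $b_0$. Let $\mu\in\Lambda_{\mathrm{node}}\otimes\Q$. Suppose that $y_1$ is a nondegenerate critical point of $W_\mu|_Y$. Then $\partial_\tau W_\mu(y_1)$ lies in the closure of $\langle J,\alpha\rangle$.
\end{proposition}

The proof occupies the rest of this section. By Lemma~\ref{L:normal}, we may use coordinates $(y,\tau,v)$ on $M$, with $v=(v_k)\in\bigoplus_{k=0}^{d-2}R'_k$, in which the surface is
\[
 f_1\cdots f_d=g^d+\sum_{k=0}^{d-2}g^kv_k.
\]
Here the spaces $R'_k$ are chosen at $y_0$ and extended over $T$.

Near $\nu\in\Sigma$, trivialize $H$ and take coordinates $a,b,z$ with $ab=f_1\cdots f_d$ and $z=g$. Give $z$ weight $1$, give $v_k$ weight $d-k$, and give $y$ and $\tau$ weight $0$. All terms on the right side of the equation have weight at least $d$. So, for fixed $z$, the critical point of the equation in $(a,b)$ also has weight at least $d$. The polynomial $h_\nu$ is the Weierstrass polynomial of the corresponding critical value. Therefore
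\begin{equation}\label{E:weights}
 h_\nu=z^d+\sum_{k=0}^{d-2}v_k(\nu)z^k+(\text{terms of weight}>d).
\end{equation}

Introduce a variable $\eta$, and substitute
\[
 v_k=\eta^{d-k}v'_k,\qquad z=\eta z',\qquad s_{\nu,i}=\eta s'_{\nu,i}\quad(\nu\in\Sigma).
\]
By~\eqref{E:weights}, $\eta^{-d}h_\nu$ is a monic polynomial in $z'$ with analytic coefficients. At $\eta=0$ it equals
\[
 h^0_\nu:=z'^d+\sum_kv'_k(\nu)z'^k.
\]
Let $B'$ be the finite flat cover of the space with coordinates $(\eta,y,v')$ that orders the roots $s'_{\nu,i}$ of these polynomials, with $\tau=0$. We consider it for $y$ near $y_1$, bounded $v'$, and small $\eta$. It has pure dimension $N+1$. Using the local branch through $b_1$ for the roots at the nodes, we get a map $B'\to B$. On each fiber with $\eta\ne0$, it is a local isomorphism to the fiber $\tau=0$ of $B$. It sends the locus
\[
 B^0:=\{\eta=0,\ y=y_1\}
\]
to $b_1$.

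Allowing $v'$ to be arbitrary, we regard $B^0$ as an affine variety. It is a weighted cone, finite and flat over the $v'$-space. For $\lambda=(a_{\nu,i})\in\Lambda_\Sigma$, define on $B^0$
\[
 W^0_\lambda:=\sum_{\nu,i}a_{\nu,i}\psi_\nu\int_0^{s'_{\nu,i}}h^0_\nu\,dz',
 \qquad
 \theta^0_\lambda:=\sum_{\nu,i}a_{\nu,i}\psi_\nu\int_0^{s'_{\nu,i}}(d_{v'}h^0_\nu)\,dz',
\]
where $\psi_\nu:=\psi_{00}(0,y_1)\ne0$ is the leading coefficient of $\Omega$ at $\nu$. We view $\theta^0_\lambda$ as a map from $B^0$ to the dual of the $v'$-space.

\begin{lemma}\label{L:Bertini}
There is $\lambda\in\Lambda_\Sigma$ such that $\theta^0_\lambda$ is finite and surjective.
\end{lemma}

\begin{proof}
Suppose that all the $W^0_\lambda$ vanish at a point of $B^0$. Then, for each $\nu$, some primitive of $h^0_\nu$ vanishes at every root of $h^0_\nu$. This primitive has degree $d+1$, so counting multiplicities shows that $h^0_\nu$ has only one root. It has no term of degree $d-1$, so $h^0_\nu=z'^d$. By Lemma~\ref{L:normal}, $v'=0$. Thus the $W^0_\lambda$ have no common zero except the vertex.

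Stratify the complement of the vertex by finitely many smooth varieties. By Bertini's theorem, for general $\lambda$, the restriction of $W^0_\lambda$ to each stratum has no critical point on its zero locus. We may take such a $\lambda$ in $\Lambda_\Sigma$, which is Zariski dense.

At a zero of $\theta^0_\lambda$ we have $dW^0_\lambda=0$, and hence $W^0_\lambda=0$ by homogeneity. So the vertex is the only zero of $\theta^0_\lambda$. The components of $\theta^0_\lambda$ are homogeneous of positive weights $k+1$, so $\theta^0_\lambda$ is finite. Its source and target have the same dimension, so it is surjective.
\end{proof}

Fix such a $\lambda$. Let $\theta:=\theta_\lambda+\eta^{d-1}\theta_\mu$. Substituting in~\eqref{E:W} gives the following identities of analytic functions on $B'$:
\begin{align}
 \eta^{1-d}\,\theta(\partial_y)&=\partial_yW_\mu(y)+O(\eta),\label{E:y}\\
 \eta^{-1-d}\,\theta(\partial_{v'_k})&=\theta^0_\lambda(\partial_{v'_k})+\eta^{d-2-k}\,\partial_{v_k}W_\mu(y)+O(\eta),\label{E:v}\\
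 \eta^{1-d}\,\theta(\partial_\tau)&=\partial_\tau W_\mu(y)+O(\eta).\label{E:tau}
\end{align}
In~\eqref{E:v}, $\theta^0_\lambda$ is defined by the same formula as before, with $y$ in place of $y_1$.

Let $C\subset B'$ be the common zero locus of the $N$ functions in \eqref{E:y} and~\eqref{E:v}. On $C\cap\{\eta=0\}$, the functions \eqref{E:y} force $y=y_1$, since $y_1$ is a nondegenerate critical point. The functions \eqref{E:v} then prescribe the value of $\theta^0_\lambda$. By Lemma~\ref{L:Bertini}, the set $C\cap\{\eta=0\}$ is finite and nonempty. Since $B'$ has pure dimension $N+1$, the germ of $C$ at one of these points is a curve that is finite over the $\eta$-line.

Parametrize a branch of this curve by $u$, over a finite extension of $K$, so that $\eta=u^e$ for some $e\ge1$. Let $b(u)$ be its image in $B$; then $b(0)=b_1$. Take $u=p^j$ with $j$ large. The point $b(u)$ is good by Proposition~\ref{P:cycles}(b). The element $\lambda+\eta^{d-1}\mu$ lies in $\Lambda_\Q$, and $b(u)$ is an isolated critical point for it in the fiber $\tau=0$. Since $J$ is a $\Q$-vector space, Proposition~\ref{P:cycles}(c) shows that the value of \eqref{E:tau} at this point lies in $\langle J,\alpha\rangle$. Letting $j\to\infty$ proves Proposition~\ref{P:multipliers}. \qed

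\section{Proof of Theorems \ref{T:local} and~\ref{T:global}}\label{S:proofs}

We need a member of $Y$ with many nodes over a field of small degree. As in the construction of S.~Chmutov~\cite{Chmutov}, we use Chebyshev polynomials.

\begin{lemma}\label{L:nodes}
After replacing $K$ by a finite extension, the following holds for every even $d\ge8$. Let $K':=K(\mu_{4d})$ and $r:=\binom{d/2-1}{3}$. There is $y_0\in Y(K')$ such that the singular points of $S_{y_0}$ outside $\Sigma$ are nodes. At least $r$ of them are $K'$-points at which the quadratic part of $\phi-1$ is equivalent over $K'$ to $x_1x_2-z^2$.
\end{lemma}

\begin{proof}
Define $C_d$ by $C_d(\zeta+\zeta^{-1})=\zeta^d+\zeta^{-d}$. Its roots $a_1,\dots,a_d$ are distinct and lie in $\Q(\mu_{4d})$. The roots of $C_d'$ are $c_j:=2\cos(j\pi/d)$ for $0<j<d$, and $C_d(c_j)=2(-1)^j$.

View $\PP^3$ as the space of polynomials $q(z)$ of degree at most $3$. Let $g$ be the coefficient of $z^3$, and let $f_i:=q(a_i)$. Any four of these linear forms are independent. For monic $q$ with roots $\xi_1,\xi_2,\xi_3$, we have
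\[
 f_1\cdots f_d=C_d(\xi_1)C_d(\xi_2)C_d(\xi_3).
\]
Where this function is nonzero, $q$ is critical if and only if $\sum_ia_i^l/q(a_i)=0$ for $l=0,1,2$. By the residue theorem for $z^lC_d'\,dz/(C_dq)$, this holds if and only if $q$ divides $C_d'$. At such a point the $\xi_i$ are distinct, so they are local coordinates. The Hessian of $\log(f_1\cdots f_d)$ is then diagonal, with entries
\[
 C_d''(c_j)/C_d(c_j)=d^2/(c_j^2-4).
\]
These are nonzero squares in $\Q(\mu_{4d})$, and so are $-1$ and $2$.

Divide $f_1$ by $8$. The surface $S'\subset\PP^3$ given by $f_1\cdots f_d=g^d$ has only nodes outside $g=0$. The triples of distinct even indices $j$ give $r$ nodes with the required quadratic part. Their coordinates in the chart $g=1$ are algebraic integers.

Choose a finite morphism $\pi\colon X\to\PP^3$ given by sections of $H$. Enlarge $K$ so that $\pi$ is \'etale at some $K$-point, and move the image of this point to the origin of the chart $g=1$. Then $\pi$ has a $K$-analytic section near the origin. After rescaling the coordinates, the section is defined on the closed unit polydisk. None of this depends on $d$.

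Now compose $\pi$ with a Zariski general element of $\operatorname{PGL}_4(K)$ close to the identity. By Kleiman's transversality theorem, $\pi$ becomes transverse to the strata of the plane arrangement and to the smooth locus of $S'$, and \'etale above the singular points of $S'$. The pullbacks of $f_1,\dots,f_d,g$ define $y_0$. The section lifts the $r$ nodes to $K'$-points.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:local}]
Enlarging $K$ does not change $J$. So we may make the choices of Setup~\ref{S:deform} and assume the conclusion of Lemma~\ref{L:nodes}. Let $d$ be large and even, and let $n:=[K':\Q_p]$. Both $m$ and $n$ are $O(d)$, while $r\sim d^3/48$. So $r>2nm$. We will show that the closure of $\langle J,\alpha\rangle$ contains a $\Q_p$-basis of $K'$. This suffices, because $n\to\infty$ as $d\to\infty$ and finite-dimensional $\Q_p$-subspaces of $\Kbar$ are closed.

Apply Section~\ref{S:series} to $y_0$. At each node $\nu$, the Morse lemma with parameters gives
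\[
 \phi-1=x_1x_2-z^2+\epsilon_\nu(y,\tau)
\]
along the deformation of $Y$, so we may take $h_\nu=z^2-\epsilon_\nu$ there. Choose local coordinates $w_1,\dots,w_m$ on $Y$ at $y_0$, over $K'$, such that the $w_1$-axis is the pencil $(1+w_1)\phi$. On this axis, $\epsilon_\nu=w_1$. Substitute
\[
 w_1=u_1^2,\qquad w_i=u_1^2u_i\quad(i\ge2).
\]
Then $\epsilon_\nu(y,0)/u_1^2$ is a power series in $u$ with constant term $1$, so $\epsilon_\nu(y,0)$ has an analytic square root. This defines a map from a polydisk to $B$, over a finite extension of $K'$, sending $0$ to $b_0$. By Proposition~\ref{P:cycles}(a,b), all small $u\in(K')^m$ map to good points. Those with $u_1\ne0$ lie over $Y^\circ$.

For each of the $r$ nodes in Lemma~\ref{L:nodes}, choose a generator of $\Lambda_\nu$. This embeds $\Z^r$ in $\Lambda_{\mathrm{node}}$. The coordinates at these nodes can be chosen over $K'$. So, for $\mu\in\Z^r$, the derivatives $\partial_yW_\mu$, $\partial_\tau W_\mu$, and $\partial_y^2W_\mu$ are convergent series in $K'[[u]][1/u_1]$.

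For each of the $n$ embeddings $\sigma\colon K'\to\Qbar_p\simeq\C$ over $\Q_p$, apply $\sigma$ to all the data, listing the inclusion first. By the computation in Lemma~\ref{L:horizontal}, the conjugate series are the expansions of the derivatives of complex thimble integrals on the conjugate threefold. The boundaries of these thimbles are disjoint. Thus Proposition~\ref{P:independent} applies. Its conditions define a Zariski open set over $\Q$ in the space of $2$-jets. So some polynomial in the entries of these jets, whose nonvanishing implies both conditions, gives a nonzero series
\[
 \Delta\bigl((u^{(\sigma)})_\sigma\bigr)
\]
in $nm$ independent variables. This series converges $p$-adically for small $u^{(\sigma)}$ with $u_1^{(\sigma)}\ne0$. The map $u\mapsto(\sigma u)_\sigma$ induces an isomorphism $(K')^m\otimes_{\Q_p}\Qbar_p\simeq\Qbar_p^{\,nm}$. Hence there are arbitrarily small $u\in(K')^m$ with $u_1\ne0$ and $\Delta((\sigma u)_\sigma)\ne0$. Fix one, and let $y\in Y^\circ(K')$ be its image.

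Each $\sigma$ is continuous, so it commutes with evaluation of our series. Condition~(a) of Proposition~\ref{P:independent} therefore says that
\[
 \Q_p^r\longrightarrow(K')^m\oplus K',\qquad\mu\longmapsto\bigl(\partial_yW_\mu(y),\,\partial_\tau W_\mu(y)\bigr)
\]
is surjective. Let $A\subseteq\Q_p^r$ be the kernel of the first component. Then the second component maps $A$ onto $K'$. By condition~(b), the Hessian $\partial_y^2W_\mu(y)$ is nondegenerate for all $\mu$ in a dense open subset of $A$. So there are $\mu_1,\dots,\mu_n\in A$ with nondegenerate Hessians such that the values $\partial_\tau W_{\mu_i}(y)$ form a $\Q_p$-basis of $K'$.

Approximate $\mu_i$ by $\mu_i'\in\Q^r$. By the implicit function theorem over $K'$, the function $W_{\mu_i'}|_Y$ has a nondegenerate critical point $y_i\in Y^\circ(K')$ near $y$. It lies under a good point. If the approximations are close enough, the values $\partial_\tau W_{\mu_i'}(y_i)$ still form a $\Q_p$-basis of $K'$. By Proposition~\ref{P:multipliers}, they lie in the closure of $\langle J,\alpha\rangle$.
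\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:global}]
The group $\CH^2(X)/p$ is unchanged by extension of algebraically closed ground fields~\cite{Lecomte}. So we may assume that $k=\C$. Choose an isomorphism $\C\simeq\Qbar_p$, a model over $K$, and a class $\alpha$ as in Lemma~\ref{L:place}.

Let $A\subseteq\CH^2(X_\Kbar)_{\hom}$ be any subgroup with torsion quotient. We claim that $A/p$ is infinite. If not, Lemma~\ref{L:finite} shows that the image of $\exp(J)$ in $\varinjlim_L\HH^1(L,V/V')$ has finite-dimensional $\Q_p$-span. The exponential map of $V/V'$ has finite-dimensional kernel. So the image of $J$ in
\[
 \bigl(D_\dR(V/V')/\Fil^0\bigr)\otimes_K\Kbar
\]
has finite-dimensional $\Q_p$-span. But pairing with $\alpha$ factors through this space. This contradicts Theorem~\ref{T:local}.

In particular, $\CH^2(X_\Kbar)_{\hom}/p$ is infinite. The group of cycles modulo homological equivalence is finitely generated, so $\CH^2(X_\Kbar)/p$ is infinite too.
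\end{proof}

\begin{proof}[Proof of Corollary~\ref{C:cover}]
Let $f\colon X'\to X$ be the morphism, and let $h$ be an ample class on $X'$. Let $A$ be the image of $\CH^2(X')_{\hom}$ under $Z\mapsto f_*(h^{\dim X'-3}\cdot Z)$. By the projection formula, $A$ contains a nonzero multiple of $\CH^2(X)_{\hom}$. By the claim in the preceding proof, $A/p$ is infinite. Hence so are $\CH^2(X')_{\hom}/p$ and $\CH^2(X')/p$.
\end{proof}

\end{document}
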